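\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Sp{\mathbb S^2}
\def\K{\mathcal K}
\def\HH{\mathcal H}
\def\e{\varepsilon}
\def\id{{\rm id}}
\def\tr{{\rm tr}\,}
\def\dv{{\rm div}}
\def\vol{{\rm vol}}

\begin{document}

\title[Stability of closed convex surfaces]{Stability of closed convex surfaces\\ under stretching of the metric:\\ the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map between the boundaries of two convex bodies of $\R^3$ which is $(1+\e)$-bi-Lipschitz for the intrinsic distances lies within $C\e^{1/2}\log^2(1/\e)$ of an isometry of $\R^3$. No smoothness or curvature bound is assumed, and $C$ depends only on an inner and an outer radius. The exponent $1/2$ is optimal, and replaces the exponent $1/24$ given by Volkov's theorem. The proof adapts an energy estimate for the linearized Monge-Amp\`ere equation from the theory of semigeostrophic flows.
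\end{abstract}

\maketitle

\section{Introduction}

A closed convex surface in $\R^3$ is determined by its intrinsic metric, up to an isometry of the space. This was proved by Cauchy and Alexandrov for polyhedra, by Cohn-Vossen and Herglotz for smooth surfaces, and by Pogorelov in general (see \cite{Ale,Pog}). The corresponding stability problem goes back to Weyl \cite{Wey} and Cohn-Vossen \cite{CV}: if the line element changes a little and the surface stays convex, how much can its shape change?

\begin{definition}\label{def:strain}
Let $S,S'$ be boundaries of convex bodies, with intrinsic distances $d,d'$. A homeomorphism $f:S\to S'$ has \emph{strain at most $\e$} if
\[
(1+\e)^{-1}d(x,y)\le d'(f(x),f(y))\le(1+\e)\,d(x,y)\qquad\forall\,x,y\in S.
\]
\end{definition}

For smooth positively curved surfaces, and perturbations which are small together with their derivatives, one can use elliptic theory \cite{Nir}. For a fixed triangulated polytope one can use the prestress stability proved by Connelly and Gortler \cite{CG}. The resulting constants depend on the curvature or on the triangulation. An estimate for general convex surfaces was obtained in 1968 by Volkov \cite{Vol}, see Theorem~\ref{thm:volkov} below. It shows that a map of strain at most $\e$ changes Euclidean distances by at most $C\e^{1/24}$.

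In the other direction, no exponent larger than $1/2$ is possible. Let $K=[-1,1]^3$, let $K'$ be the convex hull of $K$ and $(0,0,1+t)$, and let $f$ lift the top face vertically and fix the other ones. The strain of $f$ is at most $t^2/2$, while the distance between the points $(0,0,\pm1)$ increases by $t$.

To our knowledge, the correct exponent has not been determined. Our main result is that it equals $1/2$. We denote by $\K(r,R)$ the class of convex bodies which contain the ball of radius $r$, and are contained in the ball of radius $R$, both centered at the origin.

\begin{theorem}\label{thm:main}
For every $\Lambda\ge1$ there is a constant $C(\Lambda)$ with the following property. Let $K\in\K(1,\Lambda)$, let $K'\subset\R^3$ be a convex body, and let $f:\partial K\to\partial K'$ have strain at most $\e\in(0,1/2]$. Then there exists an isometry $T$ of $\R^3$ such that
\[
\max_{x\in\partial K}|f(x)-T(x)|\le C(\Lambda)\,\e^{1/2}\log^2(1/\e).
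\]
\end{theorem}

For polytopes this is a quantitative form of Cauchy's theorem, with a constant independent of the number of faces and of the dihedral angles. We point out that Volkov's theorem holds under the weaker assumption $|d'(f(x),f(y))-d(x,y)|\le\e$, and needs no inner radius. We do not determine the best exponent in that formulation (see Section~\ref{sect:open}).

Our method comes from the work of Ambrosio, Colombo, De Philippis and Figalli on the semigeostrophic equations \cite[Proposition 3.3]{ACDF}, which builds on Loeper \cite{Loe}. There, the variation of a convex potential solves a linearized Monge-Amp\`ere equation in divergence form. Although this equation may be very degenerate, its energy is bounded by the $L^1$ norm of the Hessian. The Cauchy-Schwarz inequality, with the Hessian as a weight, then gives an unweighted $L^1$ bound on the gradient.

In our problem the Monge-Amp\`ere equation is the Darboux equation for $|x|^2/2$ (see the Appendix), the variation is $w=(|x|^2-|f|^2)/2$, and the $L^1$ norm of the Hessian is the total mean curvature. The same two steps bound $w$ in $W^{1,1}$ as a function of the \emph{normal}, which plays the role of the dual variable. The higher integrability of the Hessian used in \cite{ACDF} is false for polyhedra. In its place, we carry out both steps on superlevel sets, in the manner of De Giorgi.

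Other ingredients are classical. Rolling a surface on an isometric one goes back to Darboux \cite{Dar}. Our maximum principle is a nonlinear and quantitative counterpart of the saddle property of infinitesimal bendings, and of its projective invariance, as used by Pogorelov \cite{Pog}. The link between infinitesimal rigidity and Minkowski's quadratic inequality is due to Blaschke and Weyl (see \cite{Wey,Izm}). Finally, we use Volkov's theorem itself, to put the surfaces in approximately the same position and to control a smoothing at a very small scale.

Section~\ref{sect:prel} collects the facts on convex surfaces that we need. In Section~\ref{sect:energy} we prove the energy estimate and deduce the maximum principle. In Section~\ref{sect:point} we estimate the change of the distances from an interior point, and in Section~\ref{sect:proof} we prove Theorem~\ref{thm:main}. Section~\ref{sect:open} contains some open problems, and the Appendix contains the formal computation behind the proof.

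\section{Convex surfaces and their intrinsic metric}\label{sect:prel}

From now on $c,C>0$, and the constants implicit in $O(\cdot)$, depend only on $\Lambda$. An \emph{ovaloid} is a smooth closed convex surface with positive Gauss curvature, oriented by its outer normal $n$.

\begin{theorem}[Volkov's estimate \cite{Vol}]\label{thm:volkov}
There is an absolute constant $\beta>0$ (one can take $\beta=1/24$) such that the following holds. If $f:S\to S'$ is a homeomorphism between closed convex surfaces and $|d'(f(x),f(y))-d(x,y)|\le\eta$ for all $x,y$, then
\[
\bigl||f(x)-f(y)|-|x-y|\bigr|\le C_0\,\eta^\beta\qquad\forall\,x,y\in S,
\]
where $C_0$ depends only on a bound for the intrinsic diameters.
\end{theorem}

If $S=\partial K$ with $K\in\K(1/2,2\Lambda)$, we can use the distances from four points of $S$ spanning a tetrahedron of volume at least $c$ as coordinates. It follows that $|f-\id|\le C\eta^\beta$ after moving $S'$ by an isometry. We also note that, if $K\in\K(r,R)$ and $|f-\id|\le\eta<r$, then by degree theory $f$ preserves the orientation and $S'$ bounds a body in $\K(r-\eta,R+\eta)$.

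\begin{theorem}[Solution of the Weyl problem \cite{Nir,Pog}]\label{thm:weyl}
Every smooth metric of positive curvature on $\Sp$ is induced by a smooth embedding onto an ovaloid.
\end{theorem}

\begin{theorem}[Isothermal coordinates \cite{Res}]\label{thm:iso}
For every convex body $K\subset\R^3$ there are an orientation preserving homeomorphism $\Phi:\Sp\to\partial K$ and a function $\varphi$ such that:
\begin{enumerate}
\item[(i)] $1-\Delta\varphi$ is a nonnegative measure of mass $4\pi$, and $\varphi$ is the sum of its Green potential and of a constant;
\item[(ii)] $d(\Phi(z),\Phi(z'))$ is the infimum of $\int_\gamma e^\varphi$ among rectifiable curves from $z$ to $z'$, and the area of $\Phi(G)$ is $\int_Ge^{2\varphi}$ for every Borel set $G$.
\end{enumerate}
\end{theorem}

Composing with a M\"obius map, we can prescribe the images of the basis vectors $e_1,e_2,e_3$. Let $k_\lambda(z,z')=c_\lambda k(|z-z'|^2/\lambda^2)$ be a smooth nonnegative kernel on $\Sp$, with integral one and supported in $\{|z-z'|\le\lambda\}$. For $\lambda\le1/2$ we set
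\[
\varphi_\lambda:=(1-\lambda^2)\,k_\lambda*\varphi .
\]

\begin{lemma}[Smoothing of the metric]\label{lem:smooth}
Let $K\in\K(1/2,2\Lambda)$, and assume that the points $\Phi(e_j)$ have mutual distances at least $1$. Then:
\begin{enumerate}
\item[(i)] $|\Phi(z)-\Phi(z')|\le C|z-z'|^c$, and $\|\varphi\|_{L^q}\le Cq$ for all $q\ge1$;
\item[(ii)] $\int|\Delta\varphi_\lambda|\le8\pi$ and $\int|\nabla\varphi_\lambda|^2\le C\log(1/\lambda)$;
\item[(iii)] the metric $e^{2\varphi_\lambda}g_{\Sp}$ is induced by an embedding $\Phi_\lambda$ onto an ovaloid, with $|\Phi_\lambda-\Phi|\le C\lambda^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:iso}(ii), $\Phi\in W^{1,2}$, the operator norm of $d\Phi$ is at most $e^\varphi$, and its Jacobian is $e^{2\varphi}$. So $d\Phi$ is conformal a.e. The radial projection $\partial K\to\Sp$ is $C$-bi-Lipschitz, hence $\Phi/|\Phi|$ is a normalized $C$-quasiconformal map. The theorems of Mori and Bojarski (see \cite{AIM}) give the H\"older bound and $\|e^\varphi\|_{L^{2+c}}\le C$.

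Let $\bar\varphi$ be the mean of $\varphi$. Theorem~\ref{thm:iso}(i) gives
\[
\varphi-\bar\varphi\ge-C,\qquad\|\varphi-\bar\varphi\|_{L^q}\le Cq,\qquad\|\nabla\varphi\|_{L^1}\le C.
\]
Since $c\le\int e^{2\varphi}\le C$ and $e^\varphi$ is bounded in $L^{2+c}$, we have $|\varphi|\le C$ on a set of measure at least $c$. Thus $|\bar\varphi|\le C$, and (i) follows. Part (ii) follows from $\Delta\varphi_\lambda<1$ and $|\varphi_\lambda|\le C\log(1/\lambda)$.

The metric in (iii) has positive curvature, so Theorem~\ref{thm:weyl} provides $\Phi_\lambda$. Let $d_\lambda$ be its distance, and view $d$ as a distance on $\Sp$. The mean value inequality gives $-C\le\varphi_\lambda\le\varphi+C\lambda^2$, so $d_\lambda\le(1+C\lambda^2)d$. On the other hand, $(d-d_\lambda)(z,z')$ is at most the integral of $(e^{\varphi-\varphi_\lambda}-1)_+$ along any minimizing $d_\lambda$-geodesic from $z$ to $z'$. On a nonnegatively curved surface of bounded diameter, the integral of such line integrals over all pairs of endpoints is at most $C$ times the area integral (this is the segment inequality of \cite{CC}). Therefore
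\[
\iint(d-d_\lambda)_+\,dz\,dz'\le C\int|\varphi-\varphi_\lambda|\,e^{2\varphi}\le C\lambda^c,
\]
where we used $\|\varphi-\varphi_\lambda\|_{L^1}\le C\lambda$, part (i), and H\"older's inequality. Both distances are uniformly H\"older continuous, so $|d-d_\lambda|\le C\lambda^c$ with a smaller $c$. We conclude by Theorem~\ref{thm:volkov}.
\end{proof}

\begin{lemma}[Total mean curvature]\label{lem:mean}
Let $S=\partial K$ be an ovaloid with $K\in\K(1/8,4\Lambda)$. Then $\int_S\tr dn\le C$. Moreover, if $e\in\Sp$ and $G\subset S\cap\{x\cdot e\ge1/16\}$ is a smooth open set, and $\tau$ is the unit tangent to $\partial G$, then
\[
\int_G\tr dn\le C\int_{\partial G}|dn(\tau)|.
\]
\end{lemma}

\begin{proof}
The first integral is twice the integral over $\Sp$ of the support function. For the second bound, use as a chart the central projection onto the plane $\{x\cdot e=1\}$. On $S\cap\{x\cdot e\ge1/16\}$ this chart has bounded image and distorts lengths by a bounded factor. Let $j$ be the restriction to the plane of the gauge function of $K$. At $x\in S$ the gauge has gradient $n/(x\cdot n)$, and its Hessian vanishes on $x$ and equals $dn/(x\cdot n)$ as a form on $T_xS$. Hence $\Delta j$ is comparable to $\tr dn$, and the variation of $\nabla j$ along a curve is at most $C$ times that of $n$. It remains to apply the divergence theorem to $\Delta j(y)=\dv\bigl({\rm cof}(\nabla^2j)\,y\bigr)$.
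\end{proof}

\section{The rolling motion and the energy estimate}\label{sect:energy}

In this section and in the next one, $S=\partial K$ and $S'$ are ovaloids with normals $n,n'$, and $K\in\K(1/4,3\Lambda)$. We write $X^\top$ for the tangential part of a vector, $X^\flat=X\cdot dx$, and $Jv=n\times v$. We identify $2$-forms on $S$ with functions, so that $X^\flat\wedge Y^\flat=JX\cdot Y$.

\begin{definition}\label{def:rolling}
A \emph{$\delta$-rolling} is a pair $(f,Q)$, with $f:S\to S'$ a diffeomorphism and $Q:S\to SO(3)$ smooth, such that:
\begin{enumerate}
\item[-] $Q\,(n'\circ f)=n$;
\item[-] the form $E:=dx+Q\,df$ satisfies $|E|\le\delta$;
\item[-] if the $\R^3$-valued $1$-form $\Omega$ is defined by $dQ\,Q^{-1}X=\Omega\times X$, then the \emph{twist} $\omega:=\Omega\cdot n$ satisfies $\int_S|\omega|\le\sqrt\delta$.
\end{enumerate}
\end{definition}

We always assume that $\delta\le\eta_0$ and $|f-\id|\le\eta_0$, where $\eta_0=\eta_0(\Lambda)\le1/16$ is small. Consider the positive symmetric operators on $T_xS$
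\[
B_0:=dn,\qquad B_1:=Q\,(dn')_{f(x)}\,Q^{-1},\qquad B:=B_0+B_1,\qquad A:=J^TBJ,
\]
so that $A$ is the cofactor of $B$. Set $H:=\tr B$ and $\HH:=H+|\omega|+\sqrt\delta$. Then $\int_S\HH\le C$ by Lemma~\ref{lem:mean}, and for tangent vectors $v,v'$
\begin{equation}\label{eq:CS}
v^\flat\wedge(BJv')^\flat=Av\cdot v',\qquad|B_iJv|^2\le H\,Av\cdot v.
\end{equation}
Differentiating $Q\,(n'\circ f)=n$ we get $\Omega(v)\times n=Bv-B_1Ev$. Hence
\begin{equation}\label{eq:Omega}
\begin{split}
\Omega(v)&=JBv+\omega(v)\,n+O(\delta H|v|),\\
\Omega\cdot X&=-(BJX^\top)^\flat+(X\cdot n)\,\omega+O(\delta H|X|)\qquad\forall\,X\in\R^3.
\end{split}
\end{equation}
The main quantities are\footnote{If a mirror image of $S'$ rolls on $S$, touching it at corresponding points, then $N$ is the position of the origin of the rolling body.}
\[
w:=\tfrac12\bigl(|x|^2-|f|^2\bigr),\qquad y:=Qf,\qquad N:=x+y,\qquad\xi:=N^\top.
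\]
They satisfy $N\cdot n\ge1/4$ and
\begin{equation}\label{eq:basic}
\nabla w=\xi+O(\delta),\qquad dN=\Omega\times y+E,\qquad|\Omega|+|dN|+|d\xi|\le C\HH.
\end{equation}

Fix $e\in\Sp$, and let $S_e:=S\cap\{x\cdot e\ge1/8\}$. On $S_e$ we set
\[
z:=(x+f)\cdot e\ge1/8,\qquad\zeta:=w/z.
\]
The aim of this section is the following result.

\begin{proposition}[Approximate maximum principle]\label{prop:max}
For every nonempty open set $D\subset S$ with $\overline D\subset S_e$,
\[
\max_{\overline D}|\zeta|\le\max_{\partial D}|\zeta|+C\sqrt\delta\,\log(1/\delta).
\]
\end{proposition}

The proof requires three lemmas. The first one shows that the twist has size $\delta$ in a weak sense.

\begin{lemma}\label{lem:twist}
For every Lipschitz tangent vector field $V$,
\[
\Bigl|\int_SV^\flat\wedge\omega\Bigr|\le C\delta\int_S\bigl(|dV|+\HH|V|\bigr).
\]
\end{lemma}

\begin{proof}
Since $dE=dQ\wedge df$, on a positive orthonormal frame $v_1,v_2$ we have
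\[
dE=\Omega(v_2)\times v_1-\Omega(v_1)\times v_2+O(\delta\HH).
\]
Only the normal part of $\Omega$ contributes to the tangential part of these products. Thus $JV\cdot dE=V^\flat\wedge\omega+O(\delta\HH|V|)$, and the claim follows from $\int_Sd(JV\cdot E)=0$.
\end{proof}

For $|t|\le1$, replacing $x$ by $x-te$ and $f$ by $f+te$ changes $w$, $N$, $\xi$ into
\[
w_t:=w-tz,\qquad N_t:=N+t(Qe-e),\qquad\xi_t:=N_t^\top.
\]
As in \eqref{eq:basic}, $\nabla w_t=\xi_t+O(\delta)$ and $|dN_t|+|d\xi_t|\le C\HH$. The next lemma takes the place of the linearized equation in divergence form.

\begin{lemma}[Divergence structure]\label{lem:closed}
In a neighborhood of $S_e$ there are a smooth closed $1$-form $\vartheta$, a smooth tangent field $V$, and a function $\kappa$, such that on $S_e$
\[
d\zeta\wedge\vartheta=-\kappa\,A\nabla\zeta\cdot\nabla\zeta+V^\flat\wedge\omega+O\bigl(\delta(\HH+|\nabla\zeta|)\bigr),
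\]
\[
\kappa\ge c,\qquad|V|\le C(|\nabla\zeta|+\delta)\le C,\qquad|dV|\le C(\HH+|\nabla\zeta|).
\]
\end{lemma}

\begin{proof}
We identify $\R^3$ with the imaginary quaternions. Since $S$ is simply connected, there is a smooth unit quaternion $q$ with $QX=qX\bar q$, and $dq=\frac12\Omega q$. Let $\Pi$ be the orthogonal projection onto $\R+\R e\simeq\mathbb C$, and set $Z:=\Pi(Nq)$. Then $|dZ|\le C\HH$. Since $\Pi(qe-eq)=0$, we have $Z=\Pi(N_tq)$ for every constant $t$.

We compute at a given point, choosing the constant $t$ equal to the value of $\zeta$ there. Put
\[
X=x-te,\qquad X'=f+te,\qquad Y=QX',\qquad\Psi=N_tq=Xq+qX'.
\]
At this point $|X|=|Y|$. Also $N_t\cdot n\ge1/8$, because $|t|\le C\eta_0$. In particular $X\ne0$. We have
\[
d\Psi=Eq+\tfrac12(X\Omega+\Omega Y)q.
\]
Since $X^2=Y^2$ is real, both $P=N_t$ and $P=X\Omega+\Omega Y$ satisfy $XP=PY$. So $(X\Omega+\Omega Y)N_t^{-1}$ commutes with $X$, which means that
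\[
X\Omega+\Omega Y=(a+bX)N_t
\]
for some real $1$-forms $a,b$. Comparing real parts and using $X\cdot N_t=|N_t|^2/2$, we find $b=2\,\Omega\cdot N_t/|N_t|^2$.

Now $eZ=\frac12(e\Psi+\Psi e)$ and $X\Psi=\Psi X'$. Hence, for the scalar product of $\R^4$,
\[
\langle eZ,\Psi\rangle=0,\qquad\langle eZ,X\Psi\rangle=\tfrac12|N_t|^2\,(e\cdot X+e\cdot X')=\tfrac12|N_t|^2z.
\]
The second identity gives $|Z|\ge c$. The closed form $\vartheta:=d\arg Z$ is therefore well defined, and
\[
\vartheta=\frac{\langle eZ,d\Psi\rangle}{|Z|^2}=\frac{z}{2|Z|^2}\,\Omega\cdot N_\zeta+O(\delta).
\]
Since $z\nabla\zeta=\xi_\zeta+O(\delta)$, the statement follows from \eqref{eq:CS} and \eqref{eq:Omega}, with
\[
\kappa=\frac{z^2}{2|Z|^2},\qquad V=\frac{N_\zeta\cdot n}{2|Z|^2}\,\xi_\zeta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:grad}
Let $D$ be as in Proposition~\ref{prop:max}, let $|t|\le1$, and assume that $w_t\le0$ on $\partial D$. Let $G:=D\cap\{w_t>0\}$, $\phi:=w_t\mathbf 1_G$, and $M:=\int_GH+\sqrt\delta$. Then, for every $\ell\ge\delta$,
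\[
\frac1\ell\int_{\{0<\phi<\ell\}}|\nabla\phi|^2+\int_S|\nabla\phi|+\max\phi\le CM.
\]
\end{lemma}

\begin{proof}
Note that $\int_G\HH\le CM$. With $\chi:=\min\{\phi/\ell,1\}$ we have
\[
\int\nabla\chi\cdot\xi_t=-\int\chi\,\dv\,\xi_t\le CM.
\]
Since $\nabla\phi\cdot\xi_t\ge\frac12|\nabla\phi|^2-C\delta^2$, this bounds the first term.

Now take $\ell=\delta$ and $\psi:=\chi|\xi_t|$. By the bound just proved, $\int|\nabla\psi|\le CM$. Moreover $|\nabla(\phi-\delta)_+|\le\psi+C\delta$. In the chart of Lemma~\ref{lem:mean} we apply the Lorentz space embeddings
\[
\|g\|_{L^{2,1}}\le C\|\nabla g\|_{L^1},\qquad\|g\|_{L^\infty}\le C\|\nabla g\|_{L^{2,1}},
\]
valid for compactly supported functions on $\R^2$ (see \cite{Tar}), first to $\psi$ and then to $(\phi-\delta)_+$. We obtain $\max\phi+\int_{\{\phi>\delta\}}|\nabla\phi|\le CM$. Finally, $\int_{\{0<\phi<\delta\}}|\nabla\phi|\le C\sqrt{\delta M}\le CM$.
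\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
We bound $\zeta$ from above; the same argument applies to $-\zeta$. Let $t_0:=\max_{\partial D}\zeta$ and $t_1:=\max_{\overline D}\zeta$. For $t\ge t_0$ set
\[
G_t:=D\cap\{\zeta>t\},\qquad m(t):=\int_{G_t}H,\qquad t':=t+\sqrt\delta.
\]
Since $\zeta-t=w_t/z$, Lemma~\ref{lem:grad} gives
\begin{equation}\label{eq:level}
t_1-t+\int_{G_t}|\nabla\zeta|+\frac1{\sqrt\delta}\int_{G_t\setminus G_{t'}}|\nabla\zeta|^2\le C\bigl(m(t)+\sqrt\delta\bigr).
\end{equation}

\medskip\emph{Step 1: The energy estimate.}
Assume that $m(t)\ge\sqrt\delta$, and let $\chi:=\min\{(\zeta-t)_+/\sqrt\delta,1\}$ in $D$, $\chi:=0$ elsewhere. The form $\chi\,d\zeta$ is the differential of a Lipschitz function supported in $\overline D$, so $\int\chi\,d\zeta\wedge\vartheta=0$. We use Lemma~\ref{lem:closed}, and apply Lemma~\ref{lem:twist} to $\chi V$. By \eqref{eq:level} we get
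\begin{equation}\label{eq:energy}
\int_{G_{t'}}A\nabla\zeta\cdot\nabla\zeta\le C\delta\int_{G_t}\bigl(\HH+|\nabla\zeta|+|\nabla\chi||V|\bigr)\le C\delta\,m(t).
\end{equation}

\medskip\emph{Step 2: Decay of the mean curvature.}
For a regular value $s>t_0$ of $\zeta$, Lemma~\ref{lem:mean} applied to $G_s$ and to $f(G_s)$ gives
\[
m(s)\le C\int_{\partial G_s}\bigl(|B_0\tau|+|B_1\tau|+\delta H\bigr),\qquad\tau=\frac{J\nabla\zeta}{|\nabla\zeta|}.
\]
By the coarea formula, \eqref{eq:CS}, the Cauchy-Schwarz inequality, and \eqref{eq:energy},
\[
\int_{t'}^\infty m(s)\,ds\le C\Bigl(\int_{G_{t'}}H\Bigr)^{1/2}\Bigl(\int_{G_{t'}}A\nabla\zeta\cdot\nabla\zeta\Bigr)^{1/2}+C\delta\,m(t)\le C\sqrt\delta\,m(t).
\]
As $m$ is nonincreasing, $m(t+C\sqrt\delta)\le m(t)/2$ whenever $m(t)\ge\sqrt\delta$. Since $m(t_0)\le C$, we reach a level $t\le t_0+C\sqrt\delta\log(1/\delta)$ with $m(t)<\sqrt\delta$. Then $t_1\le t+C\sqrt\delta$ by \eqref{eq:level}.
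\end{proof}

\section{The distances from an interior point}\label{sect:point}

We now pass from the local estimate to a global one.

\begin{proposition}[Stability of the radial distances]\label{prop:point}
If $\eta_0$ is small enough, for every $\delta$-rolling there exists $b\in\R^3$ such that
\[
\max_{x\in S}\bigl||x|^2-|f(x)-b|^2\bigr|\le C\sqrt\delta\,\log(1/\delta).
\]
\end{proposition}

The proof is by compactness, and the next lemma identifies the limit. It is a version, for bounded functions, of the equality case in the Brascamp-Lieb inequality \cite{BL}, and it is closely related to the results of Shenfeld and van Handel on Minkowski's quadratic inequality \cite{SvH}. We include the proof, which follows the usual $L^2$ method (compare \cite{CFM,Liv}). Support functions are $1$-homogeneous on $\R^3$, and $D$ denotes derivatives in $\R^3$.

\begin{lemma}\label{lem:BL}
Let $h$ be the support function of a convex body with the origin in its interior. Let $W\in L^\infty(\Sp)$ satisfy $\int_{\Sp}Wh^{-3}=0$ and
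\begin{equation}\label{eq:dual}
-2\int_{\Sp}W\,\dv\,Y-\int_{\Sp}h^2\,D^2h(Y,Y)\le2\int_{\Sp}W^2h^{-3}
\end{equation}
for every smooth tangent field $Y$, where $D^2h$ is understood as a measure. Then $W=b\cdot Dh$ a.e., for some $b\in\R^3$.
\end{lemma}

\begin{proof}
Let $W_j$ and $h_j-1/j$ be the averages of $W\circ R$ and $h\circ R$ on $\Sp$ with respect to smooth probability densities on $SO(3)$. We choose the densities concentrating at the identity so fast that $h\circ R\le h_j$ on their supports. Averaging \eqref{eq:dual} and then optimizing in $Y$, we get
\[
\int_{\Sp}h_j^{-2}(D^2h_j)^{-1}\nabla W_j\cdot\nabla W_j\le2\int_{\Sp}W^2h^{-3},
\]
where the inverse is taken on the tangent plane. Extend $W_j$ as a $0$-homogeneous function, and set $U_j=h_j^2/2$, $F_j=h_jW_j$, $\gamma_j=e^{-U_j}dx$ on $\R^3$. Define $U,F,\gamma$ in the same way from $h,W$. Since $D^2U_j=Dh_j\otimes Dh_j+h_jD^2h_j$, the $0$-homogeneous function $(D^2U_j)^{-1}DF_j\cdot DF_j$ equals
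\[
W_j^2+h_j(D^2h_j)^{-1}\nabla W_j\cdot\nabla W_j\qquad\text{on }\Sp.
\]
Using polar coordinates and $\int_0^\infty r^4e^{-r^2/2}dr=3\int_0^\infty r^2e^{-r^2/2}dr$, we obtain
\[
\limsup_j\int(D^2U_j)^{-1}DF_j\cdot DF_j\,d\gamma_j\le\int F^2\,d\gamma.
\]
Let $\psi\in C_c^\infty(\R^3)$ and $\mathcal L_j\psi=\Delta\psi-DU_j\cdot D\psi$. By Bochner's formula, the integral on the left is at least
\[
\int\bigl(2DF_j\cdot D\psi-D^2U_j(D\psi,D\psi)\bigr)d\gamma_j=\int\bigl(|D^2\psi|^2-2F_j\mathcal L_j\psi-(\mathcal L_j\psi)^2\bigr)d\gamma_j.
\]
Letting $j\to\infty$, and setting $\mathcal L=\Delta-DU\cdot D$, we get
\begin{equation}\label{eq:bochner}
\int|D^2\psi|^2\,d\gamma\le\int(F+\mathcal L\psi)^2\,d\gamma.
\end{equation}

If $g\in L^2(\gamma)$ is orthogonal to every $\mathcal L\psi$, then $\Delta(ge^{-U})=-\dv(ge^{-U}DU)$. So $g\in W^{1,2}_{\rm loc}$ and $\dv(e^{-U}Dg)=0$, and Caccioppoli's inequality on large balls shows that $g$ is constant. Since $\int F\,d\gamma=0$, we can therefore find $\psi_i$ with $\mathcal L\psi_i\to-F$ in $L^2(\gamma)$. By \eqref{eq:bochner} and Poincar\'e's inequality there are vectors $b_i$ such that $D^2\psi_i\to0$ and $D\psi_i-b_i\to0$ in $L^2$ of the unit ball. Hence $b_i\cdot DU\to F$ there. Finite dimensional spaces are closed, so $F=b\cdot DU=h\,b\cdot Dh$ for some $b$.
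\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:point}]
If the statement fails, there is a sequence of rollings with $\delta_k\to0$ and $\|f_k-\id\|_\infty\to0$, such that
\[
\sigma_k:=\min_b\max_{S_k}\tfrac12\bigl||x|^2-|f_k-b|^2\bigr|\ge k\sqrt{\delta_k}\log(1/\delta_k).
\]
Both $\sigma_k$ and the minimizing vectors tend to zero. Translating $S'_k$, we can assume that $\|w_k\|_\infty=\sigma_k$. We can also assume that the support functions $h_k$ of $K_k$ converge uniformly on $\Sp$ to some $h$. We mostly drop the index $k$, and set
\[
u:=w/\sigma,\qquad I:=\int_SA\nabla u\cdot\nabla u.
\]
In Steps 1--3 we only use that $|u|$ is uniformly bounded, $\sigma\to0$, and $\sqrt\delta=o(\sigma)$.

Let us call \emph{negligible} a $1$-form of the type
\[
\alpha=\bigl((c_0B_0+c_1B_1)J\nabla w\bigr)^\flat+O\bigl(|\omega|+\delta(1+H)\bigr),
\]
with $c_0,c_1$ uniformly bounded functions. The remainder has integral $O(\sqrt\delta)$, and $|\nabla u|\le C/\sigma$. Hence \eqref{eq:CS} gives
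\begin{equation}\label{eq:negl}
\int_S\bigl(|\alpha|+|du\wedge\alpha|\bigr)\le C\bigl(\sigma\sqrt I+\sigma I+\sqrt\delta/\sigma\bigr)=o(1)(1+I).
\end{equation}

\medskip\emph{Step 1: A global identity.}
Define
\[
s:=N\cdot y=\tfrac12|N|^2-w,\qquad\nu:=\frac N{|N|},\qquad a:=\nu\cdot y,\qquad\theta:=\frac{\Omega\cdot N}s.
\]
Then $s,a\ge c$ and $a^2=(\nu\cdot x)^2-2w$. By \eqref{eq:Omega}, $\theta$ is negligible. Let $\Theta:=\Omega(v_1)\times\Omega(v_2)$, for a positive orthonormal frame $v_1,v_2$, and let $\vol$ be the area form of $\Sp$. The Maurer-Cartan equation reads $d\Omega=\Theta$. By \eqref{eq:basic}, up to errors $O(\delta\HH)$,
\begin{align*}
d(\Omega\cdot N)&=\Theta\cdot N-2\,\Theta\cdot y,\\
d(s+w)\wedge(\Omega\cdot N)&=s\,\Theta\cdot N-|N|^2\,\Theta\cdot y,\\
\nu^*\vol&=|N|^{-3}s\,\Theta\cdot y.
\end{align*}
Combining these relations, and using $s=a|N|$, we find
\begin{equation}\label{eq:dtheta}
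d\theta=2w\,a^{-3}\,\nu^*\vol+s^{-1}dw\wedge\theta+O(\delta\HH).
\end{equation}
Moreover,
\[
s\,dw\wedge\theta=-A\nabla w\cdot\nabla w+(N\cdot n)\,\xi^\flat\wedge\omega+O(\delta\HH).
\]
We insert both formulas in $\int_Sd(w\theta)=0$. By Lemma~\ref{lem:twist} the term containing $\omega$ is $O(\delta)$. Dividing by $\sigma^2$, we get
\begin{equation}\label{eq:global}
\int_S\frac{1+w/s}{s}\,A\nabla u\cdot\nabla u=2\int_Su^2a^{-3}\,\nu^*\vol+o(1).
\end{equation}

\medskip\emph{Step 2: Passing to the dual variable.}
We want to replace $\nu$ by $n$. For $t\in[0,1]$ let $M_t:=(1-t)n+tN$ and $\nu_t:=M_t/|M_t|$. Then $\nu_t\cdot x\ge c$ and $|\partial_t\nu_t|\le C|\xi|$. The forms
\[
\alpha_t:=\vol(\partial_t\nu_t,d\nu_t)=|M_t|^{-3}\,J\xi\cdot\bigl((1-t)\,dn+t\,dN\bigr)
\]
are negligible, uniformly in $t$. This follows from \eqref{eq:Omega} and \eqref{eq:basic}, because the tangential part of $(JBv)\times y$ is $(y\cdot n)Bv$.

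Let $\mathcal F(\nu,x,u,w)$ be a fixed function which is smooth near the range of these variables. By Stokes' theorem on $S\times[0,1]$ and \eqref{eq:negl},
\begin{multline}\label{eq:transfer}
\Bigl|\int_S\mathcal F(\nu,x,u,w)\,\nu^*\vol-\int_S\mathcal F(n,x,u,w)\,n^*\vol\Bigr|\\
\le C_{\mathcal F}\int_0^1\!\!\int_S\bigl(|\alpha_t|+|du\wedge\alpha_t|\bigr)\,dt=o(1)(1+I).
\end{multline}
Applying this to the right hand side of \eqref{eq:global}, we see that $I$ stays bounded.

Consider $W_k:=u\circ n^{-1}$ on $\Sp$. Changing variables and using \eqref{eq:CS},
\begin{equation}\label{eq:W11}
\int_{\Sp}|\nabla W_k|=\int_S|B_0J\nabla u|\le\Bigl(\int_SH\Bigr)^{1/2}I^{1/2}.
\end{equation}
Hence, along a subsequence, $W_k$ converges in $L^1$ to some $W\in L^\infty$. From \eqref{eq:global}, and from the integral of \eqref{eq:dtheta} divided by $\sigma$, we deduce
\begin{equation}\label{eq:limit}
\lim_k\int_Ss^{-1}A\nabla u\cdot\nabla u=2\int_{\Sp}W^2h^{-3},\qquad\int_{\Sp}Wh^{-3}=0.
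\end{equation}

\medskip\emph{Step 3: The limit satisfies \eqref{eq:dual}.}
Fix a smooth tangent field $Y$ on $\Sp$; the constants in this step may depend on it. Write $Y=Y(\nu)$, and let $\upsilon:=(Y\times\nu)\cdot d\nu$. By \eqref{eq:basic} and \eqref{eq:Omega},
\[
\upsilon=|N|^{-1}\,\Omega\cdot\bigl(aY-(y\cdot Y)\nu\bigr)+O(\delta)=-\frac{a^2}s\,(BJY^\top)^\flat+\alpha,
\]
with $\alpha$ negligible. We expand the inequality $s^{-1}Av\cdot v\ge0$ for $v=\nabla u-a^2Y^\top$, and integrate by parts. By \eqref{eq:negl},
\begin{equation}\label{eq:lower}
\int_Ss^{-1}A\nabla u\cdot\nabla u\ge2\int_Su\,d\upsilon+\int_S(\nu\cdot x)^2\,(Y\cdot dx)\wedge\upsilon+o(1).
\end{equation}

In both integrals on the right we can replace $\nu$ by $n$, with an error $o(1)$. For the first one this is \eqref{eq:transfer}. The second integrand is the pull-back of a fixed $2$-form on $\Sp\times\R^3$. So Stokes' theorem bounds the error by $C\int_0^1\int_S(|\alpha_t|+|\xi|)\,dt$, and
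\[
\int_S|\xi|^2=-\int_Sw\,\dv\,\xi+O(\delta)\le C\sigma.
\]
After the replacement $\upsilon$ becomes $-(B_0JY)^\flat$. Since $J^TB_0J=(\det B_0)B_0^{-1}$ and $B_0^{-1}=D^2h_k(n)$, the right hand side of \eqref{eq:lower} equals
\[
-2\int_{\Sp}W_k\,\dv\,Y-\int_{\Sp}h_k^2\,D^2h_k(Y,Y)+o(1).
\]
The measures $D^2h_k$ converge weakly to $D^2h$, so \eqref{eq:dual} follows from \eqref{eq:limit}.

\medskip\emph{Step 4: Conclusion.}
By Lemma~\ref{lem:BL}, $W=b\cdot Dh$. We now replace $f_k$ by $f_k+\sigma_kb$, and denote by a hat the new quantities. By the definition of $\sigma$ we have $\|\hat w\|_\infty\ge\sigma$. On the other hand $\hat u=u-b\cdot x+o(1)$ and $n^{-1}=Dh_k$, so $\hat W_k\to0$ in $L^1$. Steps 1 and 2 apply to the new sequence. Thus $\hat I\to0$ by \eqref{eq:limit}, and $\hat W_k\to0$ in $W^{1,1}(\Sp)$ by \eqref{eq:W11}.

Fix a geodesic triangulation of $\Sp$ whose triangles have diameter at most $1/(24\Lambda)$. Averaging over $SO(3)$, we find for each $k$ a rotated copy such that the integral of $|\hat W_k|+|\nabla\hat W_k|$ over its edges tends to zero. Then $\hat W_k\to0$ uniformly on the edges.

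Let $D$ be the preimage under $n$ of one of the open triangles, and let $e$ be a point of that triangle. On $\overline D$ we have $x\cdot e\ge x\cdot n-3\Lambda|n-e|\ge1/8$. Proposition~\ref{prop:max} gives
\[
\max_{\overline D}|\hat w|\le o(\sigma)+C\sqrt\delta\log(1/\delta)=o(\sigma).
\]
These sets cover $S$, which contradicts $\|\hat w\|_\infty\ge\sigma$.
\end{proof}

\section{Proof of the stability estimate}\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat rollings, and then reduce the general case to them.

\medskip\emph{Step 1: Rollings.}
Let $(f,Q)$ be a $\delta$-rolling with $K\in\K(1/2,2\Lambda)$, and let $\rho:=\sqrt\delta\log(1/\delta)$. We claim that, if $\delta$ and $\|f-\id\|_\infty$ are small enough, then $f$ is within $C\rho$ of an isometry.

We apply Proposition~\ref{prop:point} with the origin placed at $a_0=0$ and at $a_j=e_j/4$, $j=1,2,3$. We obtain points $b_j$ such that
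\[
|x-a_j|^2=|f(x)-b_j|^2+O(\rho)\qquad\text{on }S.
\]
The affine function $|x-a_j|^2-|x-b_j|^2$ is then small on $S$, so $b_j$ is close to $a_j$. Subtracting the equation with $j=0$ from the other three gives a uniformly invertible linear system for $f(x)$. Hence
\[
f(x)-b_0=Mx+v+O(\rho),
\]
with a matrix $M$ close to the identity and a small vector $v$.

The quadratic polynomial $|x|^2-|Mx+v|^2$ is $O(\rho)$ on $S$, and equals $-|v|^2$ at the origin. Every line through the origin meets $S$ on both sides, at distances between $1/2$ and $2\Lambda$. By interpolation at these three points, all the coefficients of the polynomial are $O(\rho+|v|^2)$. Its linear part gives $|v|\le C\rho+C|v|^2$, hence $|v|\le C\rho$. Its quadratic part then gives $|M^TM-{\rm Id}|\le C\rho$, and the claim follows.

\medskip\emph{Step 2: Smoothing the surfaces.}
Let now $K,K',f$ be as in the theorem. We can assume that $\e$ is small and, by Theorem~\ref{thm:volkov}, that $|f-\id|\le C\e^\beta$. Let $(\Phi,\varphi)$ and $(\Phi',\varphi')$ be isothermal coordinates for $K$ and $K'$, with $\Phi(e_j)$ a positive multiple of $e_j$ and $\Phi'(e_j)=f(\Phi(e_j))$. Set
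\[
L:=\log(1/\e),\qquad\lambda:=\e^{C_1}.
\]
We choose $C_1=C_1(\Lambda)\ge1$ so large that the quantities $C\lambda^c$ in Lemma~\ref{lem:smooth} are at most $\e$. We obtain embeddings $\Phi_\lambda,\Phi_\lambda'$ onto ovaloids, within $\e$ of $\Phi,\Phi'$. In particular they preserve the orientation.

\medskip\emph{Step 3: Smoothing the map.}
The map $F:=(\Phi')^{-1}\circ f\circ\Phi$ is a $(1+\e)^2$-quasiconformal map of $\Sp$ which fixes $e_1,e_2,e_3$. Its Jacobian $J_F$ satisfies
\begin{equation}\label{eq:conf}
\varphi=\varphi'\circ F+\tfrac12\log J_F+O(\e)\qquad\text{a.e.}
\end{equation}
We recall three standard facts (see \cite{AB,AIM}). First, $|F-\id|\le C\e$. Second, $\|\nabla g\|_{L^q}\le Cq\|\bar\partial g\|_{L^q}$ for $q\ge2$ and $g$ compactly supported in the plane. Third, $F\in W^{1,q}$ if $q\e\le c$.

In a stereographic chart, $|\bar\partial(F-\id)|\le C\e(1+|\partial(F-\id)|)$. We take $q=L$, multiply $F-\id$ by a cutoff function, and absorb the gradient term. Arguing in the same way for $F^{-1}$, we get
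\[
\|F^{\pm1}-\id\|_{W^{1,q}(\Sp;\R^3)}\le C\e L.
\]
Since $\lambda^{-2/q}\le C$, H\"older's inequality and Lemma~\ref{lem:smooth}(i) show that, on every ball $U\subset\Sp$ of radius $10\lambda$,
\begin{equation}\label{eq:local}
\frac1{|U|}\int_U|d(F^{\pm1}-\id)|^4\le C(\e L)^4,\qquad\frac1{|U|}\int_U|\varphi'|^4\le CL^4.
\end{equation}
By Morrey's inequality, the oscillation of $F^{\pm1}-\id$ on $U$ is at most $C\e L\lambda$. Let $F_\lambda$ be the radial projection on $\Sp$ of $\id+k_\lambda*(F-\id)$. Then
\[
|F_\lambda-F|\le C\e L\lambda,\qquad\|F_\lambda-\id\|_{C^1}\le C\e L,
\]
and so $F_\lambda$ is a diffeomorphism. We claim that $g:=\varphi'_\lambda\circ F_\lambda-\varphi_\lambda$ satisfies
\begin{equation}\label{eq:g}
\|g\|_\infty+\int_{\Sp}|\nabla g|^2\le C\e L^2.
\end{equation}

By a change of variables,
\[
(k_\lambda*\varphi')(F_\lambda(z))=\int k_\lambda(F_\lambda(z),F(z'))\,J_F(z')\,\varphi'(F(z'))\,dz'.
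\]
The kernel $k_\lambda(F_\lambda(z),F(z'))$ vanishes for $|z-z'|>3\lambda$, and differs from $k_\lambda(z,z')$ by $O(\e L\lambda^{-2})$. By \eqref{eq:local}, the quadratic means of $J_F-1$ and $\varphi'\circ F$ on $\{|z-z'|\le3\lambda\}$ are $O(\e L)$ and $O(L)$. So the integral equals $k_\lambda*(\varphi'\circ F)(z)+O(\e L^2)$. Similarly, the inequality $|\log J_F|\le|J_F-1|+|1/J_F-1|$ and \eqref{eq:local} give $k_\lambda*|\log J_F|\le C\e L$. The uniform bound in \eqref{eq:g} now follows from \eqref{eq:conf}.

Next, by Lemma~\ref{lem:smooth}(ii),
\begin{align*}
\int|\nabla g|^2&=\int\nabla(g\circ F_\lambda^{-1})\cdot\nabla\varphi'_\lambda-\int\nabla g\cdot\nabla\varphi_\lambda+O\bigl(\e L\|\nabla g\|_{L^2}\|\nabla\varphi'_\lambda\|_{L^2}\bigr)\\
&\le16\pi\|g\|_\infty+C\e L^{3/2}\|\nabla g\|_{L^2},
\end{align*}
which completes the proof of \eqref{eq:g}.

\medskip\emph{Step 4: Construction of a rolling.}
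Let $\tilde f:=\Phi'_\lambda\circ F_\lambda\circ\Phi_\lambda^{-1}$. By the choice of $\lambda$,
\begin{equation}\label{eq:close}
|\Phi_\lambda-\Phi|+|\tilde f\circ\Phi_\lambda-f\circ\Phi|\le C\e.
\end{equation}
In particular $\tilde f$ is uniformly close to the identity. Let $P(z)\in SO(3)$ be the rotation of least angle which sends $z$ to $F_\lambda(z)$, so that $\|P-{\rm Id}\|_{C^1}\le C\e L$. Given a local positive orthonormal frame $\bar v_1,\bar v_2$ on $\Sp$, the vectors
\[
v_i:=e^{-\varphi_\lambda}\,d\Phi_\lambda(\bar v_i),\qquad v_i':=e^{-\varphi'_\lambda\circ F_\lambda}\,d\Phi'_\lambda(P\bar v_i)
\]
form positive orthonormal frames at corresponding points of the two ovaloids. Define $Q\in SO(3)$ by $Qv_i'=-v_i$ and $Qn'=n$. This does not depend on the frame, and $|dx+Q\,d\tilde f|\le C\e L^2$ by \eqref{eq:g}.

Differentiating $Qv_1'=-v_1$ gives $\omega=dv_1\cdot v_2-dv_1'\cdot v_2'$. A conformal factor $e^{2\varphi_\lambda}$ adds $*d\varphi_\lambda$ to the connection form, so on $\Sp$
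\[
\omega=*d\varphi_\lambda-F_\lambda^*(*d\varphi_\lambda')+O(\e L)=-*dg+O\bigl(\e L(1+|\nabla\varphi'_\lambda|\circ F_\lambda)\bigr).
\]
The $L^2$ norm of a $1$-form is conformally invariant, and the ovaloids have bounded area. Hence \eqref{eq:g} and Lemma~\ref{lem:smooth}(ii) show that the $L^1$ norm of $\omega$ on the first ovaloid is at most $C\sqrt\e\,L$.

Thus $(\tilde f,Q)$ is a $\delta$-rolling with $\delta=C\e L^2$. By Step 1, $\tilde f$ is within $C\sqrt\e\,L^2$ of an isometry, and by \eqref{eq:close} so is $f$.
\end{proof}

\section{Open problems}\label{sect:open}

We do not know whether the logarithmic factor in Theorem~\ref{thm:main} can be removed. One logarithm comes from the iteration in Proposition~\ref{prop:max}, and the other from the smoothing of the map.

A second question is whether the constant can be chosen to depend only on the diameter. Our proof uses the inner radius throughout. Because of the compactness argument in Section~\ref{sect:point}, it also gives no explicit value for $C(\Lambda)$.

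Finally, under the additive hypothesis of Theorem~\ref{thm:volkov} the best exponent lies between $1/24$ and $1/2$. That hypothesis gives no pointwise information on the strain, so one would need a version of Section~\ref{sect:energy} in which $E$ is only small on average with respect to the mean curvature.

\appendix
\section{The linearized Darboux equation}

The following formal computation is not used in the proofs, but it explains their relation with \cite{ACDF}. On an ovaloid with metric $g$ and Gauss curvature $\kappa$, let $\rho=|x|^2/2$, $p=x\cdot n$, $B=dn$, and $A={\rm cof}\,B$. Then $g-\nabla^2\rho=pB$ and $p^2=2\rho-|\nabla\rho|^2$. So $\rho$ solves the Monge-Amp\`ere equation
\[
\det(g-\nabla^2\rho)=\kappa\,(2\rho-|\nabla\rho|^2).
\]
If the metric is fixed, a variation $w$ of $\rho$ satisfies $-p\,\tr(A\nabla^2w)=2\kappa(w-\nabla\rho\cdot\nabla w)$. Since $\dv A=0$ and $\nabla p=B\nabla\rho$, this is equivalent to
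\[
\dv\bigl(p^{-2}A\nabla w\bigr)+2\kappa p^{-3}w=0.
\]
Identity \eqref{eq:dtheta} is a nonlinear form of this equation. Translations produce the solutions $z=x\cdot e$, and where $z>0$ the quotient $\zeta=w/z$ solves
\[
\dv\bigl(z^2p^{-2}A\nabla\zeta\bigr)=0.
\]
The closed form $\vartheta$ of Lemma~\ref{lem:closed} is the nonlinear counterpart of this flux.

\end{document}
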